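\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\kk}{\mathcal{K}}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Fundamental groups of lc singularities]{Fundamental groups of lc singularities via toric boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we give a short proof of a theorem of Figueroa and Moraga:
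the fundamental group of a closed $3$-manifold smoothly embedded in $\rr^4$ is the local fundamental group of an isolated log canonical singularity of dimension $4$.
The manifold splits the boundary of a smooth projective toric variety into two divisors.
We obtain the singularity by perturbing the two equations of the cone over their intersection.
The argument does not depend on the dimension.
As a consequence, every finitely presented group is the local fundamental group of an isolated log canonical singularity of dimension $5$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic topological invariant of a normal complex singularity $(X;x)$ is its {\em local fundamental group} $\pi_1^{\rm loc}(X;x)$, the fundamental group of a small punctured neighborhood of $x$.
Mumford showed that this group detects smoothness in dimension $2$~\cite{Mum61}.
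In dimension $3$, it can be any finitely presented group, by the work of Kapovich and Koll\'ar~\cite{KK14}.
The singularities of the minimal model program are more constrained.
Braun proved that the group is finite for klt singularities~\cite{Bra21}.
For log canonical (lc) singularities, Koll\'ar found $3$-fold examples whose groups are cyclic extensions of surface groups~\cite{Kol11}.
Figueroa and Moraga then realized the surface groups themselves in dimension $3$, and the free groups in dimension $4$~\cite{FM23}.

\subsection{Four-dimensional log canonical singularities}
Our purpose is to give a simpler proof of the following result, which is~\cite[Theorem 8]{FM23}.\footnote{In~\cite{FM23}, the compactness of $M$ is implicit in the statement and is used in the proof. It cannot be dropped: local fundamental groups are finitely presented, while the group of an open subset of $\rr^3$ need not be finitely generated.}

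\begin{introthm}\label{thm:main}
If a closed connected $3$-manifold $M$ embeds smoothly in $\rr^4$, then
$\pi_1(M)\simeq \pi_1^{\rm loc}(X;x)$ for some isolated lc singularity $(X;x)$ of dimension $4$.
In particular, all free groups of finite rank are realized by such singularities.
\end{introthm}

The original proof has three stages.
First, $M$ is approximated in the dual of the Freudenthal triangulation of $\rr^4$, and the resulting polyhedral complex is made smooth by combinatorial blow-ups, whose existence is checked case by case.
Second, toric $3$-folds are glued along this complex into a projective simple normal crossing (snc) Calabi--Yau variety.
Third, after further blow-ups, this variety is given as input to Koll\'ar's construction of singularities with a prescribed exceptional divisor~\cite[Theorem 8, Propositions 9 and 10]{Kol11}.

We need no polyhedral resolution and no gluing, and two explicit equations take the place of Koll\'ar's theorem.
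Our remaining tools are standard facts from toric geometry and topology.

\subsection{Higher dimensions}
Since the case analysis disappears, the proof works in any dimension.

\begin{introthm}\label{thm:general}
Let $n\geq 2$ and let $\Gamma$ be a group. Assume that either
\begin{enumerate}
\item[(i)] $\Gamma$ is the fundamental group of a closed connected $n$-manifold smoothly embedded in $\rr^{n+1}$, or
\item[(ii)] $\Gamma$ is finitely presented and $n\geq 4$.
\end{enumerate}
Then $\Gamma\simeq\pi_1^{\rm loc}(X;x)$ for some isolated lc singularity $(X;x)$ of dimension $n+1$ with $K_X$ Cartier.
\end{introthm}

Part (ii) confirms the expectation, stated in~\cite[Section 7]{FM23}, that dimension $5$ suffices for all finitely presented groups.

\subsection{Perturbed cones}
The singularities come from the following statement.

\begin{introthm}\label{thm:cone}
Let $W$ be a smooth projective variety of dimension $n+2$, with $n\geq 2$.
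Let $A$ and $B$ be effective divisors such that $A+B$ is reduced and snc, $K_W+A+B\sim 0$, and $T:=A\cap B$ is non-empty and connected.
Let $H$ be an ample line bundle on $W$, and let $S_T\to T$ be the circle bundle of $H^{-1}|_T$.
Then there is an isolated lc singularity $(X;x)$ of dimension $n+1$, with $K_X$ Cartier, such that
\[
\pi_1^{\rm loc}(X;x)\simeq \pi_1(S_T).
\]
\end{introthm}

The space $S_T$ is the link of the cone over $T$.
This cone is in general not normal.
We perturb its equations $a=b=0$, inside the cone over $W$, by general terms of higher order.
This makes the singularity isolated, and we show that it leaves the fundamental group of the link unchanged.

To deduce Theorem~\ref{thm:main}, we take $W$ to be a toric blow-up of $\pp^5$.
The dual complex of its boundary is a triangulated $4$-sphere, in which we place $M$.
The vertices on one side of $M$ give $A$, and the others give $B$.
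Then $T$ has the same fundamental group as $M$, and so does $S_T$ for a suitable $H$.

\subsection{Earlier work}
Several ideas below are borrowed.
Modeling $M$ by a union of toric varieties is the idea of~\cite{FM23}, and our $T$ is a counterpart of the complex that appears there before the combinatorial blow-ups.
It need not have normal crossings, so we do not recover the statements of~\cite{FM23} about snc varieties and smooth polyhedral complexes.
The closest precedent for Theorem~\ref{thm:cone} is~\cite{Kol11}.
Local equations of the form $x_1\cdots x_k=t^mu$ appear there (see also~\cite{Kol14}), as does the perturbation of a reducible cone inside a larger cone~\cite[Remark 20]{Kol11}.
So does the observation that a node on the double locus identifies the loops around the two branches~\cite[Proposition 10]{Kol11}, which underlies Step 3 of Proposition~\ref{prop:link}.
Blowing up in order to kill the last cyclic kernel is a device of~\cite{KK14,FM23}.
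Splittings of a toric boundary are familiar from nef-partitions~\cite{BB96}, although we ask for no positivity of $A$ or $B$.
What we add is the observation that the reducible variety can be found, with codimension two, in a single toric variety, and can be perturbed there without being resolved.

Section~\ref{sec:prelim} collects the standard facts that we use.
Section~\ref{sec:toric} constructs $W$, $A$, $B$, and $H$.
Theorem~\ref{thm:cone} is proved in Section~\ref{sec:cone}, and Theorems~\ref{thm:main} and~\ref{thm:general} in Section~\ref{sec:proofs}.
Section~\ref{sec:examples} contains two examples and an open question.

\section{Preliminaries}\label{sec:prelim}

All varieties are complex, and topological notions refer to the Euclidean topology.

\subsection{Log canonical singularities and toric varieties}
Our terminology for pairs is that of~\cite{KM98}.
Whether a pair is lc depends only on its analytic germs.
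We use three facts about toric varieties.
\begin{enumerate}
\item[(T1)] If $Z$ is a normal toric variety and $\Delta$ is a reduced invariant divisor with $K_Z+\Delta$ Cartier, then $(Z,\Delta)$ is lc~\cite[Proposition 11.4.24]{CLS11}.
\item[(T2)] Blowing up a closed stratum of a smooth projective toric variety gives a smooth projective toric variety. The dual complex of the boundary changes by the stellar subdivision of the corresponding simplex~\cite[\S 3.3]{CLS11}.
\item[(T3)] Smooth projective toric varieties are simply connected~\cite[\S 12.1]{CLS11}.
\end{enumerate}

\subsection{Neighborhoods and fundamental groups}
We use the nerve theorem and the stability of semialgebraic neighborhoods in the following forms.
\begin{enumerate}
\item[(N1)] If a paracompact space has an open cover whose non-empty finite intersections are contractible, then it is homotopy equivalent to the nerve~\cite[Corollary 4G.3]{Hat02}.
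\item[(N2)] If a finite simplicial complex is covered by subcomplexes whose non-empty intersections (the subcomplexes themselves included) are connected and simply connected, then it has the same $\pi_0$ and $\pi_1$ as the nerve~\cite[Theorem 6]{Bjo03}.
\item[(S)] Let $r$ be a proper continuous semialgebraic map from a semialgebraic set to $[0,\infty)$. For small $\epsilon$, the map $r$ is a trivial fibration over $(0,\epsilon)$, and the inclusion $\{r=0\}\subset\{r<\epsilon\}$ is a homotopy equivalence (see~\cite[\S\S 9.2--9.3]{BCR98} and~\cite{Dur83}).
\end{enumerate}

The next two lemmas are well known. The second goes back to Fox~\cite{Fox57}.

\begin{lemma}\label{lem:nested}
Consider two nested families of subspaces of a topological space.
Assume that the inclusions within each family are homotopy equivalences, and that every member of either family contains a member of the other.
Then the members of the two families are homotopy equivalent.
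\end{lemma}

\begin{proof}
Choose $O_1\subset O_1'\subset O_2\subset O_2'$ alternately from the two families.
The inclusion $O_1'\subset O_2$ has both a left and a right homotopy inverse.
\end{proof}

\begin{lemma}\label{lem:covers}
Let $U$ be a connected, locally contractible space and let $U^\circ\subset U$ be open.
Assume that every point of $U$ has a basis of open neighborhoods $N$ such that $N\cap U^\circ$ is non-empty and connected, and all loops in $N\cap U^\circ$ are null-homotopic in $U^\circ$.
Then $U^\circ$ is connected and $\pi_1(U^\circ)\to\pi_1(U)$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $j\colon U^\circ\to U$ be the inclusion.
A locally constant sheaf of sets $\mathcal{L}$ on $U^\circ$ is constant on each $N\cap U^\circ$.
Since these sets are non-empty and connected, $j_*\mathcal{L}$ is locally constant.
For the same reason, $j_*j^*\mathcal{M}=\mathcal{M}$ for every locally constant sheaf $\mathcal{M}$ on $U$.
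Thus, restriction is an equivalence between the covering spaces of $U$ and those of $U^\circ$.
\end{proof}

\section{From polyhedra to toric boundaries}\label{sec:toric}

In this section, we turn a polyhedron in a sphere into a splitting of a toric boundary.
Let $\Sigma\subset\rr^{n+2}$ be the boundary of an $(n+2)$-simplex, with $n\geq 2$.
It is an $(n+1)$-sphere, and it is the dual complex of the toric boundary of $\pp^{n+2}$.
A {\em polyhedron} in $\Sigma$ is a finite union of linear simplices.

\begin{definition}\label{def:deleted}
Let $P\subset\Sigma$ be a polyhedron.
Let $\kk$ be a subdivision of $\Sigma$ in which $P$ is a {\em full} subcomplex, i.e., $P$ contains every simplex whose vertices it contains.
Let $\lambda\colon\Sigma\to[0,1]$ be affine on the simplices of $\kk$, equal to $0$ at the vertices in $P$, and equal to $1$ at the other vertices.
The {\em deleted neighborhood} of $P$ is $\Omega:=\{0<\lambda<1\}$.
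\end{definition}

The sets $\{\lambda<\epsilon\}$ form a basis of neighborhoods of $P=\lambda^{-1}(0)$.
Moreover, $\Omega\simeq\lambda^{-1}(\frac12)\times(0,1)$, with $\lambda$ as second coordinate.
By Lemma~\ref{lem:nested}, the homotopy type of $\Omega$ does not depend on $\kk$.

The following lemma is classical (see~\cite[Chapter I]{Zee63}).

\begin{lemma}\label{lem:stellar}
Every polyhedron $P\subset\Sigma$ becomes a full subcomplex after a finite sequence of stellar subdivisions of $\Sigma$.
\end{lemma}

\begin{proof}
A derived subdivision of a complex is obtained by choosing an interior point $\hat\sigma$ of each simplex $\sigma$ and performing stellar subdivisions at these points, in order of decreasing dimension.
Its simplices are spanned by $\hat\sigma_0,\dots,\hat\sigma_p$ for chains $\sigma_0\subset\dots\subset\sigma_p$.
Given an affine function $h$, choose $\hat\sigma$ in $\{h=0\}$ whenever $h$ takes both signs on $\sigma$.
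Then $h$ takes both signs on no new simplex, so its sign ($+$, $0$, or $-$) is constant on the interior of each one.

Do this in turn for the finitely many affine functions that cut out the simplices forming $P$.
Now $P$ is a closed union of open simplices, hence a subcomplex.
One more derived subdivision makes it full.
\end{proof}

\begin{proposition}\label{prop:toric}
Let $P\subset\Sigma$ be a polyhedron whose deleted neighborhood $\Omega$ is non-empty and connected.
Then there exist $W$, $A$, $B$, and $H$ as in Theorem~\ref{thm:cone} for which $\pi_1(S_T)\simeq\pi_1(\Omega)$.
\end{proposition}

\begin{proof}
Subdivide $\Sigma$ as in Lemma~\ref{lem:stellar}.
Call an edge {\em mixed} if exactly one of its vertices lies in $P$.
Mixed edges exist because $\Omega\neq\emptyset$.
Perform one last stellar subdivision, at a top-dimensional simplex containing a mixed edge, and call the result $\kk$.
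The new vertex is not in $P$, so $P$ is still full.
We compute $\Omega$ using $\kk$.

By (T2), $\kk$ is the dual complex of the boundary of a smooth projective toric variety $W$, an iterated blow-up of $\pp^{n+2}$.
Let $A$ be the sum of the boundary components whose vertices lie in $P$, and let $B$ be the sum of the others.
Then $A+B$ is reduced and snc, and $K_W+A+B\sim 0$.

The variety $T=A\cap B$ is the union of the closed strata of the mixed edges.
The set $\Omega$ is the union of the open stars of the mixed edges.
These two covers have the same nerve: in both, the members indexed by $e_1,\dots,e_p$ meet if and only if the vertices of these edges span a simplex $\sigma$ of $\kk$.
In that case, the intersection in $T$ is the closed stratum of $\sigma$, which is connected and simply connected by (T3).
The intersection in $\Omega$ is the open star of $\sigma$, which is contractible.
By (N1) and (N2), $T$ is connected and $\pi_1(T)\simeq\pi_1(\Omega)$.

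The last subdivision corresponds to the blow-up $\mu\colon W\to W'$ of a point.
Its exceptional divisor $E\simeq\pp^{n+1}$ is a component of $B$, and some component of $A$ meets $E$ in a hyperplane.
Hence, $T$ contains a line $\ell\subset E$.
For $H'$ sufficiently ample on $W'$, the line bundle $H:=\mu^*H'\otimes\oo_W(-E)$ is ample and has degree $1$ on $\ell$.
The restriction of $S_T$ to $\ell$ is then the $3$-sphere.
Thus, the fiber of $S_T\to T$ is null-homotopic in $S_T$, and $\pi_1(S_T)\simeq\pi_1(T)$.
\end{proof}

\section{From toric boundaries to lc singularities}\label{sec:cone}

In this section, we prove Theorem~\ref{thm:cone}, whose notation and hypotheses we keep throughout.

\subsection{The singularity}
Let $p\colon V\to W$ be the total space of $H^{-1}$.
We identify $W$ with the zero section, which is cut out by the tautological section $t$ of $p^*H^{-1}$.
Let $a$ and $b$ be sections of $\oo_W(A)$ and $\oo_W(B)$ defining $A$ and $B$.
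Fix $m\geq 1$ such that $\oo_W(A)\otimes H^m$ and $\oo_W(B)\otimes H^m$ are very ample.
Let $f$ and $g$ be general sections of these two bundles, with zero divisors $F$ and $G$.
We define
\begin{equation}\label{eq:Y}
Y:=\{\,a=t^mf,\quad b=t^mg\,\}\subset V.
\end{equation}
Note that $Y\cap\{t=0\}=T$ as schemes.

The generality of $f$ and $g$ is used in two ways.
First, $A+B+F+G$ is reduced and snc by Bertini's theorem.
Second, $Y\setminus T$ is smooth of codimension $2$ in $V\setminus W$.
Indeed, as $f$ and $g$ vary, the solutions of~\eqref{eq:Y} with $t\neq 0$ form an affine bundle over $V\setminus W$, and generic smoothness applies to its projection to the space of pairs $(f,g)$.

Let $w\in T$ be a point lying on $k$ components of $A$ and on $k'$ components of $B$.
Set $\alpha=1$ if $w\in F$ and $\alpha=0$ otherwise. Define $\beta$ in the same way using $G$.
Choose analytic coordinates on $W$, centered at $w$, that include equations $x_1,\dots,x_k$ and $y_1,\dots,y_{k'}$ of these components, an equation $u$ of $F$ if $\alpha=1$, and an equation $v$ of $G$ if $\beta=1$.
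After we trivialize the line bundles and absorb units into $x_1$ and $y_1$, the equations~\eqref{eq:Y} read
\begin{equation}\label{eq:local}
x_1\cdots x_k=t^mu^\alpha,\qquad y_1\cdots y_{k'}=t^mv^\beta .
\end{equation}

\begin{proposition}\label{prop:lc}
The scheme $Y$ is normal of pure dimension $n+1$.
After discarding the connected components of $Y$ that miss $T$, there is a proper morphism $\phi\colon Y\to X$ that contracts $T$ to a point $x$ and maps $Y\setminus T$ isomorphically onto $X\setminus\{x\}$.
Here, $(X;x)$ is an isolated lc singularity with $K_X\sim 0$.
\end{proposition}

\begin{proof}
Since $T$ is reduced of pure dimension $n$ and $Y\setminus T$ has dimension $n+1$, the scheme $Y$ is a local complete intersection of pure dimension $n+1$.
It is smooth off $T$, and also at the smooth points of the Cartier divisor $T$.
By Serre's criterion, it is normal.

Let $Z\subset\cc^{n+3}$ be defined by~\eqref{eq:local}.
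These equations are homogeneous for suitable positive weights.
As $Z$ is normal at the origin, it is therefore normal and connected, hence irreducible.
Solving for $x_1$ and $y_1$ shows that $Z\cap(\cc^*)^{n+3}$ is a subtorus.
Thus, $Z$ is a toric variety and $\{t=0\}$ is a reduced invariant divisor on it.
By (T1), the pair $(Y,T)$ is lc.
Moreover, $K_V+W\sim p^*K_W$, so adjunction gives
\[
K_Y+T\sim p^*(K_W+A+B)|_Y\sim 0.
\]

Since $H$ is ample, the natural morphism from $V$ to the affine cone $\operatorname{Spec}\bigoplus_{i\geq 0}H^0(W,H^i)$ is proper, contracts $W$ to the vertex, and is an isomorphism elsewhere.
Let $X$ be the normalization of the image of $Y$, and let $\phi\colon Y\to X$ be the induced morphism.
As $T$ is connected, it maps to a single point $x$, and $X\setminus\{x\}\simeq Y\setminus T$ is smooth.
Choose the canonical divisor $K_Y=-T$.
Then $K_X=\phi_*K_Y=0$ and $K_Y+T=\phi^*K_X$.
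We conclude that $X$ is lc.
\end{proof}

\subsection{The link}
To compare the link of $x$ with $S_T$, we use polar coordinates along $W$, in the manner of A'Campo~\cite{ACa75}.

\begin{proposition}\label{prop:link}
We have $\pi_1^{\rm loc}(X;x)\simeq\pi_1(S_T)$.
\end{proposition}

\begin{proof}
\textit{Step 1:} We put the link and $S_T$ in a common space.

\smallskip
Endow $H^{-1}$ with a semialgebraic Hermitian metric, for instance the Fubini--Study metric given by a very ample power of $H$.
Let $S\subset V$ be the unit circle bundle, and set
\[
\widehat Y:=\{(s,r)\in S\times[0,\infty)\mid rs\in Y\}.
\]
The function $r$ is proper on $\widehat Y$.
Its zero set is $S_T$, and the complement of $S_T$ is $Y\setminus T\simeq X\setminus\{x\}$.
For small $\epsilon$, let $U:=\{r<\epsilon\}$ and $U^\circ:=\{0<r<\epsilon\}$.
By (S) and Lemma~\ref{lem:nested}, $U$ is homotopy equivalent to $S_T$, and $U^\circ$ is homotopy equivalent to a small punctured ball around $x$ in $X$.
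It remains to check the hypotheses of Lemma~\ref{lem:covers} at the points of $S_T$.

\medskip
\textit{Step 2:} We describe $U$ near a point $s\in S_T$.

\smallskip
Use the coordinates~\eqref{eq:local} at the image of $s$ in $T$.
Write $t=|t|e^{i\theta}$ and $\tau=|t|^m$, and replace $x_1$ and $y_1$ by $e^{-im\theta}x_1$ and $e^{-im\theta}y_1$.
After a translation of $\theta$, this identifies a neighborhood of $s$ in $U$ with a neighborhood of the origin in
\[
R:=\{\,x_1\cdots x_k=\tau u^\alpha,\quad y_1\cdots y_{k'}=\tau v^\beta\,\}\subset\cc^{n+2}\times\rr_\theta\times[0,\infty)_\tau .
\]
Here, $U^\circ$ corresponds to $\{\tau>0\}$.
Let $N$ be the intersection of $R$ with a small ball around the origin, and let $N^\circ:=N\cap\{\tau>0\}$.
Since $R$ is invariant under a scaling with positive weights, the inclusion $N^\circ\subset R\cap\{\tau>0\}$ is a homotopy equivalence.

Where $\tau>0$, the first equation can be solved for $u$ if $\alpha=1$, leaving $x_1,\dots,x_k$ free.
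If $\alpha=0$, it can be solved for $x_1$, leaving $x_2,\dots,x_k\in\cc^*$.
The second equation behaves in the same way.
So, $R\cap\{\tau>0\}$ is the product of a Euclidean space and some copies of $\cc^*$.
Hence, $N^\circ$ is non-empty and connected, and
\begin{equation}\label{eq:local-group}
\pi_1(N^\circ)\simeq\zz^{(1-\alpha)(k-1)}\times\zz^{(1-\beta)(k'-1)},
\end{equation}
by the winding numbers of $x_2,\dots,x_k$ if $\alpha=0$ and of $y_2,\dots,y_{k'}$ if $\beta=0$.

Assume that $\alpha=0$ and $2\leq j\leq k$.
Let $s'\in N\cap S_T$ be any point at which $x_1$, $x_j$, and $y_1$ vanish, while the other $x$'s and $y$'s do not.
Such points exist.
For small $\tau>0$, consider the loop in $N^\circ$, with parameter $\psi\in[0,2\pi]$, given by
\[
x_j=\sqrt{\tau}\,e^{i\psi},\qquad
x_1=\frac{\sqrt{\tau}\,e^{-i\psi}}{\prod_{h\neq 1,j}x_h},\qquad
y_1=\frac{\tau v^\beta}{y_2\cdots y_{k'}},
\]
the remaining coordinates being those of $s'$.
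It represents the generator of~\eqref{eq:local-group} attached to $x_j$, and it shrinks to $s'$ as $\tau\to 0$.
In other words:
\begin{enumerate}
\item[$(*)$] the generator attached to $x_j$ has a representative in every neighborhood of $s'$.
\end{enumerate}
The generators attached to the $y$'s have the symmetric property.

Call a point of $S_T$ {\em good} if it has a neighborhood in $U$ all of whose loops contained in $U^\circ$ are null-homotopic in $U^\circ$.
Being good is an open condition.
We must show that all points are good.

\medskip
\textit{Step 3:} We show that the points with $k+k'=3$ are good.

\smallskip
By symmetry, assume that $k=2$ and $k'=1$.
Such a point lies over a connected component $Q$ of the intersection of two components of $A$ and one of $B$.
More precisely, it lies over the complement $Q^\circ\subset Q$ of the other components of $A+B$.
The variety $Q$ is smooth and projective of dimension $n-1\geq 1$.
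In particular, $Q^\circ$ and $S|_{Q^\circ}$ are connected.

The ample divisor $F$ meets $Q$, and it meets $Q^\circ$ because $A+B+F$ is snc.
Over $F\cap Q^\circ$, we have $\alpha=1$, so the group~\eqref{eq:local-group} is trivial and the points are good.
At any other point $s$ of $S|_{Q^\circ}$, this group has a single generator.
If $s$ is a limit of good points $s'$ of $S|_{Q^\circ}$, then this generator is null-homotopic in $U^\circ$ by $(*)$, so $s$ is good.
Thus, the set of good points is non-empty, open, and closed in $S|_{Q^\circ}$.
Hence, it is all of $S|_{Q^\circ}$.

\medskip
\textit{Step 4:} We conclude.

\smallskip
Let $s\in S_T$ be arbitrary.
By $(*)$, each generator of $\pi_1(N^\circ)$ has representatives arbitrarily close to a point with $k+k'=3$.
By Step 3, it is null-homotopic in $U^\circ$.
So, $s$ is good.
Lemma~\ref{lem:covers} now gives $\pi_1(U^\circ)\simeq\pi_1(U)$, and Step 1 completes the argument.
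\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Combine Proposition~\ref{prop:lc} and Proposition~\ref{prop:link}.
\end{proof}

\section{Log canonical singularities with prescribed group}\label{sec:proofs}

In this section, we choose the polyhedron $P$ and deduce the two realization theorems.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Proposition~\ref{prop:toric} and Theorem~\ref{thm:cone}, it is enough to find a polyhedron $P\subset\Sigma$ whose deleted neighborhood $\Omega$ is non-empty and connected, with $\pi_1(\Omega)\simeq\Gamma$.

In case (i), let $M\subset\rr^{n+1}\subset S^{n+1}$ be the given manifold.
It divides the sphere into two compact smooth manifolds with boundary $M$.
Let $P$ be one of them.
By Whitehead's theorems, a smooth triangulation of $M$ extends to both sides, and any two smooth triangulations of $S^{n+1}$ have isomorphic subdivisions~\cite[Theorems 10.5 and 10.6]{Mun66}.
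Hence, there is a homeomorphism $S^{n+1}\simeq\Sigma$ under which $P$ is a polyhedron.
Apply Lemma~\ref{lem:nested} to the sets $\{0<\lambda<\epsilon\}$ and to the collars $M\times(0,\epsilon)$ on the other side of $M$.
It shows that $\Omega$ is homotopy equivalent to $M$.

In case (ii), let $P$ be a connected finite simplicial complex of dimension at most $2$ with $\pi_1(P)\simeq\Gamma$.
Since $n+1\geq 5$, placing its vertices in general position embeds $P$ linearly in a facet of $\Sigma$.
The open set $\{\lambda<1\}$ is a piecewise linear $(n+1)$-manifold that deformation retracts onto $P$.
The set $\Omega$ is the complement of $P$ in this manifold, and $P$ has codimension at least $3$.
By general position, $\Omega$ is connected and $\pi_1(\Omega)\simeq\pi_1(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is Theorem~\ref{thm:general}(i) with $n=3$.
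For the second, take $M=\#^d(S^1\times S^2)$.
It is the boundary of a regular neighborhood of a wedge of $d$ circles in $\rr^4$, and its fundamental group is free of rank $d$.
\end{proof}

\section{Examples and questions}\label{sec:examples}

We begin with an instance of the construction that needs no subdivision.

\begin{example}
Let $W=\pp^2\times\pp^3$ and $H=\oo(1,1)$.
Let $A$ and $B$ be the pull-backs of the toric boundaries of the two factors.
Then $T$ is the product of a triangle of lines and a tetrahedron of planes, so $\pi_1(T)\simeq\zz$.
It contains curves of $H$-degree $1$.
Thus, for general forms $f$ and $g$ of bidegrees $(4,1)$ and $(1,5)$, the equations
\[
x_0x_1x_2=tf,\qquad y_0y_1y_2y_3=tg
\]
give an isolated lc $4$-fold singularity with local fundamental group $\zz$.
\end{example}

The next example shows why Theorem~\ref{thm:cone} assumes $n\geq 2$.

\begin{example}
Let $W=\pp^3$, $H=\oo(1)$, $A=\{z_0z_1=0\}$, and $B=\{z_2z_3=0\}$.
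Then $T$ is a cycle of four lines and $\pi_1(S_T)\simeq\zz$.
For general cubics $f$ and $g$, the surface $\{z_0z_1=f,\ z_2z_3=g\}\subset\cc^4$ has a cusp singularity at the origin, whose link is a torus bundle over the circle.
Here, the strata $Q$ in Step 3 of Proposition~\ref{prop:link} are points, so $F$ and $G$ miss them.
\end{example}

\begin{remark}
Koll\'ar asked whether the fundamental group of a resolution of an lc singularity is restricted in any way~\cite[Question 24]{Kol11}.
It is not.
In our examples, $Y$ is understood as a small neighborhood of $T$, and $\pi_1(Y\setminus T)\to\pi_1(Y)\simeq\pi_1(T)$ is an isomorphism.
This map factors through the fundamental group of a resolution of $Y$ that is an isomorphism over $Y\setminus T$, and $\pi_1(Y\setminus T)$ surjects onto that group.
So, the resolution has fundamental group $\Gamma$ as well.
\end{remark}

By Theorem~\ref{thm:general}, isolated lc singularities realize all finitely presented groups from dimension $5$ on.
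They do not in dimension $3$, by~\cite[Theorem 7]{FM23}.
Our argument leaves open the remaining case, which was raised in~\cite[Section 7]{FM23}.

\begin{question}
Which finitely presented groups are local fundamental groups of isolated lc singularities of dimension $4$?
\end{question}

\end{document}
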